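\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sy}{sys}
\DeclareMathOperator{\sr}{SR}
\DeclareMathOperator{\area}{area}

\title{Flat metrics with large systoles in a given conformal class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every conformal metric on a closed Riemann surface we find a holomorphic quadratic differential in whose flat metric every simple closed curve is at least as long, while the area grows by at most an absolute factor. In large genus and in the presence of a spectral gap, an abelian differential does the same. As a consequence, almost every Riemann surface of large genus $g$ underlies a translation surface whose systolic ratio has the maximal order $\log^2(g)/g$. In the opposite direction we sharpen Gromov's systolic inequality to $\log^2(d)/g$, where $d$ is the gonality, and show that translation surfaces attain this order for all $2\le d\le g$.\\
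\\
Keywords: translation surfaces, systoles, quadratic differentials, gonality.\\
Mathematics Subject Classification (2020): 30F10, 30F30, 32G15 and 53C23.
\end{abstract}

\section{Introduction}

A \textit{translation surface} is a closed Riemann surface $X$ together with a non-zero abelian differential $\omega$. It carries the flat metric $|\omega|$, which has cone points at the zeros of $\omega$. In the same way a holomorphic quadratic differential $q$ defines the flat metric $|q|^{1/2}$ of a \textit{half-translation surface}. Both are \textit{conformal metrics} on $X$, by which we mean Borel densities $\rho(z)|dz|\geq 0$ of finite positive area. For a closed curve $\gamma$ let $\ell_\rho(\gamma)$ be the infimum of the $\rho$-lengths in its free homotopy class. The \textit{systole} $\sy(\rho)$ is the infimum of $\ell_\rho(\gamma)$ over all non-contractible $\gamma$, and
\[
\sr(\rho)=\frac{\sy(\rho)^2}{\area(\rho)}
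\]
is the \textit{systolic ratio}. Throughout, $X$ has genus $g\geq2$.

Gromov \cite{gr} proved that $\sr(\rho)$ is at most of order $\log^2(g)/g$, and Katz and Sabourau \cite{ks1} obtained the asymptotic constant $1/\pi$. Columbus, Herrlich, Muetzel and Weitze-Schmith\"usen \cite{chmw} conjectured that translation surfaces reach this order. Buser, Makover and Muetzel \cite{bmm} reached $\log(g)/(g\log\log(g))$ for infinitely many $g$ by gluing slit tori along graphs of large girth. Dozier \cite{do} then proved the conjecture, using covers of a fixed translation surface.

These constructions produce special Riemann surfaces, and the conformal class matters: on hyperelliptic surfaces the systolic ratio is only $O(1/g)$ (see \cite{ks2}, \cite{bmm}). In this article we fix $X$ and ask two questions. How much is lost by allowing only the finite dimensional family of flat metrics instead of all conformal metrics? And which property of $X$ lies behind the hyperelliptic bound?

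The first theorem says that only a constant factor is lost, and this for all simple closed curves at once. We write $\lambda_1(X)$ for the first positive Laplace eigenvalue of the hyperbolic metric of $X$.

\begin{thm}[Domination by flat metrics]\label{thm:dom}
Let $\rho$ be a conformal metric on $X$.
\begin{enumerate}
\item[(i)] There is a holomorphic quadratic differential $q$ on $X$ such that
\[
\area(q)\leq C\area(\rho)\quad\text{and}\quad \ell_q(\gamma)\geq\ell_\rho(\gamma)\ \text{ for all simple closed curves }\gamma .
\]
Here $C$ is an absolute constant.
\item[(ii)] For every $\lambda>0$ there is a constant $C_\lambda$ with the following property. If $\lambda_1(X)\geq\lambda$ and $g\geq C_\lambda$, then there is an abelian differential $\omega$ on $X$ such that
\[
\area(\omega)\leq C_\lambda\area(\rho)\quad\text{and}\quad \ell_\omega(\gamma)\geq\ell_\rho(\gamma)\ \text{ for all simple closed curves }\gamma .
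\]
\end{enumerate}
In particular $\sr(q)\geq\sr(\rho)/C$ and $\sr(\omega)\geq\sr(\rho)/C_\lambda$. If the constants may also depend on a lower bound for the hyperbolic systole of $X$, then both statements hold for all closed curves.
\end{thm}

For a system of \emph{disjoint} curves, (i) holds with $C=1$ by the theorem of Jenkins and Strebel (\cite{je}, \cite{st}). That theory does not apply to curves that cross, which is the difficulty in the conformal systolic problem, also known as the minimal area problem \cite{zw}. Theorem \ref{thm:dom} shows that quadratic differentials solve this problem up to a factor that depends neither on $X$ nor on its genus. Some hypothesis is needed in (ii), as we explain at the end of Section 2.

It follows that translation surfaces with large systoles exist over almost all of moduli space.

\begin{thm}[Large systoles on almost every surface]\label{thm:generic}
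There is a constant $c>0$ such that, with Weil--Petersson probability tending to one as $g\to\infty$, a Riemann surface of genus $g$ carries an abelian differential $\omega$ with
\[
\sr(\omega)\geq c\,\frac{\log^2(g)}{g}.
\]
\end{thm}

Both theorems are proved in Section 2. The differential is the maximizer of an explicit functional. The idea of extracting many simultaneous lower bounds from one maximizer comes from the plank theorems of Bang \cite{bn} and Ball \cite{ba}; see also \cite{om}. Lower bounds of this kind do not suffice here, because a large holomorphic function can be very small along a curve. We add an interaction term to the functional which excludes this.

The second question is answered by the \textit{gonality}, the least degree of a non-constant meromorphic function on $X$.

\begin{thm}[Surfaces of small gonality]\label{thm:gon}
Let $X$ have gonality at most $d$ and let $\rho$ be a continuous conformal metric on $X$.
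\begin{enumerate}
\item[(i)] For every $0<\theta<1$ there are $\lfloor\theta g\rfloor$ homologically independent loops on $X$ of length at most $C_\theta\log(d)\sqrt{\area(\rho)/g}$, where $C_\theta$ depends only on $\theta$.
\item[(ii)] As $d\to\infty$ we have, uniformly in $g$, $X$ and $\rho$,
\[
\sr(\rho)\leq\Big(\frac1\pi+o(1)\Big)\frac{\log^2(d)}{g}.
\]
\end{enumerate}
\end{thm}

The gonality is at most $g+1$, so this refines the results of \cite{bps} and \cite{ks1}, which enter the proof. For $d=2$ and non-positive curvature, about $2g/3$ short loops that extend to a homology basis are found in \cite{bmm}. For the hyperbolic metric, a bound on the systole in terms of the gonality is due to Hwang and To \cite{ht}.

Let $\sr^{tr}(g,d)$ be the supremum of the systolic ratios of all translation surfaces of genus $g$ and gonality at most $d$.

\begin{thm}[The order in every genus and gonality]\label{thm:sharp}
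There are constants $c,C>0$ such that
\[
c\,\frac{\log^2(d)}{g}\leq\sr^{tr}(g,d)\leq C\,\frac{\log^2(d)}{g}\qquad\text{for all } 2\leq d\leq g.
\]
\end{thm}

The hyperelliptic bound and Dozier's theorem are, up to constants, the two ends of this range. Theorems \ref{thm:gon} and \ref{thm:sharp} are proved in Section 3.

\section{Flat metrics with large systoles}

We prove the two parts of Theorem \ref{thm:dom} together. A \textit{differential} means an abelian differential if $k=1$ and a holomorphic quadratic differential if $k=2$. The metric of a differential $\phi$ is $|\phi|^{1/k}$.

We fix $0<\eps\leq1/100$. If $k=1$ we assume that $\lambda_1(X)\geq\lambda$, that $\eps$ is small in terms of $\lambda$, and that $g$ is large in terms of $\eps$ and $\lambda$. In this section $c$ and $C$ are positive constants that may change from line to line. They depend only on $\eps$ and, if $k=1$, on $\lambda$.

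\subsection{Tubes and charts}

Consider a primitive closed hyperbolic geodesic of length $l<\eps$. The corresponding annular cover of $X$ is
\[
\{z\in\C/\Z : |y|<H\},\qquad y=\operatorname{Im}z,\quad H=\frac{\pi}{2l}>150,
\]
with the metric $l|dz|/\cos(ly)$. At $|y|=H-t$ this density lies between $1/t$ and $\pi/(2t)$. By the collar lemma \cite[Chapter 4]{bu} the cylinders $|y|\leq H-1$ embed disjointly in $X$. We put $H'=H-10$ and call $T=\{|y|<H'\}$ a \textit{tube}. If $\phi=f\,dz^k$ on the cylinder, we let $a_T(\phi)$ be the mean of $f$ over a horizontal circle. It does not depend on the circle.

Let $K$ be the complement of the tubes. A component of $K$ is \textit{exceptional} if $k=2$ and the component is a pair of pants. All other components are \textit{ordinary}.

We define a conformal metric $\mu$ as follows. On each cylinder $|y|\leq H-2$ we replace the hyperbolic density by its boundary value, a constant between $1/2$ and $1$. Elsewhere we keep the hyperbolic metric. \emph{Distances, balls and neighborhoods refer to $\mu$.} On the $3$-neighborhood of $K$, the metric $\mu$ is comparable to the hyperbolic metric and the hyperbolic injectivity radius is at least $c$. The exceptional components are uniformly bi-Lipschitz to one fixed compact pair of pants.

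There is a number $r=r(\eps)\leq1/10$ such that for every $x\in X$ we have a conformal embedding $\iota_x$ of the unit disk $\D$ with
\[
\iota_x(0)=x,\qquad \tfrac r2|dz|\leq\iota_x^*\mu\leq2r|dz|.
\]
Indeed, we may use small Euclidean disks where $|y|\leq H-3$ and small hyperbolic disks elsewhere. Thus $B(x,r/4)\subset\iota_x(\frac12\D)$ and $\iota_x(\D)\subset B(x,2r)$. For a differential $\phi$ we set
\[
|\phi|_\mu=|\phi|^{1/k}/\mu,\qquad F(x)=\sup_{B(x,r/4)}|\phi|_\mu .
\]
The mean value inequality in the charts gives
\begin{equation}\label{eq:mean}
c\area_\phi(B(x,r/4))\leq F(x)^2\leq C\area_\phi(B(x,1)).
\end{equation}
Hadamard's three circles theorem, applied along a chain of charts, gives the following.
\begin{itemize}
\item[(H)] Let $x$ and $x'$ be joined by a path of length at most $C$. If $|\phi|_\mu\leq C|\phi|_\mu(x')$ on the $\frac12$-neighborhood of the path, then $F(x)\geq c|\phi|_\mu(x')$.
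\end{itemize}

\subsection{Concentrated differentials}

We need differentials that have a definite part of their area at a prescribed place. This is the only step that uses the spectral gap.

\begin{lem}\label{lem:tube}
For every tube $T$ there is a differential $\psi\neq0$ with $H|a_T(\psi)|^{2/k}\geq\frac14\area(\psi)$.
\end{lem}

\begin{proof}
Let $k=2$. Let $\psi$ be the push-forward of $dz^2$ from the annular cover to $X$, so that $\area(\psi)\leq2H$. On the embedded cylinder $|y|\leq H-1$ we have $\psi=(1+e)\,dz^2$, where $e$ is the contribution of the other preimages of this cylinder. They lie in $H-1<|y|<H$, hence $\int|e|\leq2$. Therefore $|a_T(\psi)-1|\leq1/(H-1)$, which proves the claim.

Let $k=1$. The real form $\alpha$ that equals $dy/(2H')$ on $T$ and vanishes elsewhere is closed, and $\|\alpha\|^2=1/(2H')$. Write $\alpha=\eta+du$, where $\eta$ is harmonic and $u$ has hyperbolic mean zero. Let $u_\pm$ be the means of $u$ over the circles $y=\pm H'$. On the bands $H'\leq|y|\leq H'+1$ the hyperbolic density is at least $1/10$. The trace inequality on these bands and the spectral gap give $|u_\pm|\leq C'\|du\|$, where $C'$ depends only on $\lambda$. Hence
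\[
\|du\|^2=\langle du,\alpha\rangle=\frac{u_+-u_-}{2H'}\leq\frac{C'}{H'}\|du\| .
\]
As $\eps$ is small in terms of $\lambda$, we get $\|\eta\|^2=\|\alpha\|^2-\|du\|^2\geq1/(4H)$. The abelian differential $\psi$ with real part $\eta$ has area $\|\eta\|^2$, and
$|a_T(\psi)|\geq\langle\eta,\alpha\rangle=\|\eta\|^2$. The claim follows.
\end{proof}

\begin{lem}\label{lem:ball}
Let $B$ be a ball of radius $r/10$ that meets an ordinary component of $K$. Then there is a differential $\psi\neq0$ with $\area_\psi(B)\geq c\area(\psi)$.
\end{lem}

\begin{proof}
The ball contains a concentric embedded hyperbolic disk $\Delta$ whose radius depends only on $\eps$.

\medskip
\emph{The case $k=2$.} Suppose that the best constant tends to zero along a sequence $X_n=\D/\Gamma_n$, where $\Delta$ lifts to a fixed disk about $0$. A subsequence of $\Gamma_n$ converges geometrically to a torsion free Fuchsian group $\Gamma$. The limit $\D/\Gamma$ is not a thrice punctured sphere, for otherwise the component met by $B$ would be exceptional for large $n$. Hence $\D/\Gamma$ carries a non-zero integrable holomorphic quadratic differential.

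The Poincar\'e series $\Theta_\Gamma P=\sum_{h\in\Gamma}h^*(P\,dz^2)$ maps the integrable holomorphic functions on $\D$ onto the space of such differentials and has norm at most one \cite[Chapter III]{kr}. Polynomials are dense, so $\Theta_\Gamma P\neq0$ for some polynomial $P$. The translates of $\Delta$ under $\Gamma_n$ are disjoint. The terms with $h(\Delta)\subset\{|z|>s\}$ therefore contribute at most $\pi(1-s^2)\sup_\D|P|$ to the norm in $L^1(\Delta)$. It follows that $\Theta_{\Gamma_n}P\to\Theta_\Gamma P$ in $L^1(\Delta)$. Since the total area of $\Theta_{\Gamma_n}P$ is at most $\int_\D|P|$, this is a contradiction.

\medskip
\emph{The case $k=1$.} Let $\beta$ be the maximum of $\area_\psi(\Delta)/\area(\psi)$. If $\beta$ is small, we find an almost conformal map of degree one to the sphere. As in Hersch's argument \cite{he}, such a map produces a function of small energy. Integrals of functions are taken with respect to hyperbolic area.

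Identify $\Delta$ with $\D$ and fix a smooth function $\chi$ with compact support in $\D$ that equals one for $|z|\leq1/2$. The $(0,1)$-form $\alpha=z^{-1}\bar\partial\chi$ has an orthogonal decomposition $\alpha=\bar\partial u+\bar\omega$, with $\omega$ holomorphic and $u$ of mean zero. From $\|\omega\|^2=\langle\alpha,\bar\omega\rangle$, from $\|du\|^2=2\|\bar\partial u\|^2$ and from the spectral gap we get
\begin{equation}\label{eq:hodge}
\|\omega\|^2\leq C\beta,\qquad\int_X|u|^2\leq C .
\end{equation}
The function $f=\chi/z-u$ is a smooth map from $X$ to the Riemann sphere. It has one simple pole, so it has degree one, and $\bar\partial f=\bar\omega$ away from the pole.

For $R\geq3$ put $h(w)=\min\{1,\log^+(R|w|)/\log R\}$ and $v=h\circ f$. Then $|\nabla h|\leq R$ and $\int_\C|\nabla h|^2=2\pi/\log R$. If $J_f$ is the Jacobian of $f$, then $(|f_z|+|f_{\bar z}|)^2\leq2J_f+4|f_{\bar z}|^2$. The degree formula yields
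\begin{equation}\label{eq:energy}
\|dv\|^2\leq\frac{4\pi}{\log R}+CR^2\beta .
\end{equation}
We have $v=1$ on $E=\{|f|\geq1\}$. On $\{|z|\leq1/2\}\setminus E$ we have $|u|\geq1/(2|z|)$. Since $|z|^{-2}$ is not integrable, \eqref{eq:hodge} forces $E$ to have area at least $c$. Also by \eqref{eq:hodge}, the set $\{v\neq0\}$ has area at most $CR^2$. If $g$ is so large that this is at most half the area of $X$, then
\[
\|dv\|^2\geq\frac\lambda2\int_Xv^2\geq c,
\]
with $c$ independent of $R$. We choose $R$ with $4\pi/\log R\leq c/2$. Then \eqref{eq:energy} bounds $\beta$ from below.
\end{proof}

\subsection{Construction of the differential}

The next lemma combines the concentrated differentials into a single one.

\begin{lem}\label{lem:plank}
Let $J$ be the vertex set of a finite simple graph with degrees at most $N$. For $j\in J$ let $m_j\geq0$, and let $p_j\geq0$ be a function on the space of differentials such that $p_j^k$ is a seminorm. Assume that $\sum_jp_j(\psi)^2\leq N\area(\psi)$ for all $\psi$, and put $\beta_j=\max_{\psi\neq0}p_j(\psi)^2/\area(\psi)$. Then there is a differential $\phi$ with
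\[
\area(\phi)\leq4N\sum_jm_j^2,\qquad
p_j(\phi)\geq\frac{\beta_j}{4}\Big(m_j+\frac1{N^2}\sum_{i\sim j}p_i(\phi)\Big)\quad\text{for all }j\in J.
\]
\end{lem}

\begin{proof}
We consider the functional
\[
\Phi(\phi)=\sum_jm_jp_j(\phi)+\frac1{N^2}\sum_{\text{edges }\{i,j\}}p_i(\phi)p_j(\phi)-\area(\phi).
\]
The sum over the edges is at most $\frac N2\sum_jp_j(\phi)^2$. Hence
\[
\Phi(\phi)\leq\Big(N\area(\phi)\sum_jm_j^2\Big)^{1/2}-\frac12\area(\phi).
\]
So $\Phi$ attains its maximum at some $\phi$, and $\Phi(\phi)\geq\Phi(0)=0$ gives the bound on the area.

Let $\psi$ be any differential and put $\phi_t=\phi+e^{\sqrt{-1}\,t}\psi$. We write $\langle\,\cdot\,\rangle$ for the mean over $t\in[0,2\pi]$. Then
\[
\langle\area(\phi_t)\rangle\leq\area(\phi)+\area(\psi).
\]
For $k=1$ this is an equality, and for $k=2$ it follows from the triangle inequality. The logarithm of a seminorm is subharmonic on complex lines, and a seminorm is invariant under rotations. Therefore, for every $i$,
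\[
\langle\log p_i(\phi_t)\rangle\geq\max\{\log p_i(\phi),\log p_i(\psi)\}.
\]
Fix $j$. We use the second lower bound for the index $j$ and the first one for all other indices. By Jensen's inequality,
\[
\langle p_j(\phi_t)\rangle\geq p_j(\psi),\qquad\langle p_i(\phi_t)p_j(\phi_t)\rangle\geq p_i(\phi)p_j(\psi)\quad(i\sim j),
\]
and the mean of every positive term of $\Phi$ not involving $j$ is at least its value at $\phi$. With $W=m_j+N^{-2}\sum_{i\sim j}p_i(\phi)$ we obtain
\[
0\geq\langle\Phi(\phi_t)\rangle-\Phi(\phi)\geq W\big(p_j(\psi)-p_j(\phi)\big)-\area(\psi).
\]
We may assume $\beta_jW>0$. Take $\psi$ realizing $\beta_j$, scaled so that $p_j(\psi)=\beta_jW/2$. Then $\area(\psi)=\beta_jW^2/4$, and $p_j(\phi)\geq\beta_jW/4$ follows.
\end{proof}

We now turn to the given metric $\rho$. For $x\in X$ let
\[
m(x)=\area_\rho(B(x,1))^{1/2}.
\]
For a tube $T$ let $A_T$ be the $\rho$-area of the $2$-neighborhood of the union of $T$ and the exceptional components adjacent to it, and put $e_T=\sqrt{A_T/H}$. Note that $\sum_TA_T\leq C\area(\rho)$.

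\begin{prop}\label{prop:phi}
There is a differential $\phi$ with $\area(\phi)\leq C\area(\rho)$ whose function $F$ has the following properties.
\begin{enumerate}
\item[(a)] $F(x')\leq CF(x)$ whenever $x$ and $x'$ have distance at most $1$.
\item[(b)] $F\geq cm$ on the ordinary components of $K$.
\item[(c)] $F\geq ce_T$ on every tube $T$ and on the exceptional components adjacent to $T$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a maximal $r/10$-separated set of points $x_j$ in the $3$-neighborhood of $K$. The balls $B_j=B(x_j,r/10)$ cover this neighborhood. We apply Lemma \ref{lem:plank} to the set of these balls and all tubes, with
\begin{align*}
p_j(\psi)&=\area_\psi(B_j)^{1/2}, & m_j&=\area_\rho(B(x_j,2))^{1/2},\\
p_T(\psi)&=\sqrt H\,|a_T(\psi)|^{1/k}, & m_T&=\sqrt{A_T}.
\end{align*}
Two balls are adjacent if their centers have distance at most $3$. A tube is adjacent to the balls whose centers have distance at most $2$ from its boundary. By the charts, a ball of radius $3$ contains at most $C$ of the $x_j$. Moreover $p_T(\psi)^2\leq\area_\psi(T)$. So the hypotheses hold with $N\leq C$, and the squares of the weights have sum at most $C\area(\rho)$. Using Lemmas \ref{lem:tube} and \ref{lem:ball} we obtain $\phi$ with $\area(\phi)\leq C\area(\rho)$ such that
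\begin{equation}\label{eq:key}
p_j(\phi)\geq c\Big(m_j+\sum_{i\sim j}p_i(\phi)\Big)
\end{equation}
whenever $j$ is a tube or a ball meeting an ordinary component. In particular $|a_T|^{1/k}\geq ce_T$, where $a_T=a_T(\phi)$. We verify (a)--(c) according to the position of $x$.

\medskip
\emph{Case 1: $x$ lies in an ordinary component.} Choose $j$ with $x\in B_j$. Then $B_j\subset B(x,r/4)$, so $F(x)\geq cp_j(\phi)$. As $m_j\geq m(x)$, inequality \eqref{eq:key} gives (b). The ball $B(x,2)$ is covered by $B_j$ and its neighbors. Hence \eqref{eq:mean} and \eqref{eq:key} give $F(x')\leq Cp_j(\phi)\leq CF(x)$.

\medskip
\emph{Case 2: $x$ lies in an exceptional component $P$.} Here $k=2$. Let $M=\max_P|\phi|_\mu$. Let $T$ be a tube attached to $P$, say along $y=H'$, and write $\phi=f\,dz^2$. On the circle $y=H'+1$ we have $|f|\leq M^2$, and so $|a_T|\leq M^2$. On the circle $y=-H'$ we have $|f|\leq CH|a_T|$, by \eqref{eq:mean} and by \eqref{eq:key} for the index $T$.

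We expand $f$ in a Fourier series. We estimate the modes that decay downwards from the first circle and those that decay upwards from the second. For $0\leq y\leq H'$ this gives
\[
|f|\leq CM^2+CH|a_T|e^{-2\pi H'}\leq CM^2 .
\]
Thus $|\phi|_\mu\leq CM$ on the $3$-neighborhood of $P$. Since $P$ has bounded diameter, (H) gives $F(x)\geq cM$. This implies (a). It also implies (c), because $M\geq|a_T|^{1/2}$.

\medskip
\emph{Case 3: $x$ lies in a tube $T$.} Write $\phi=f\,dz^k$, and let $u(y)$ be the logarithm of the maximum of $|f|$ on the circle of height $y$. The function $u$ is convex, and $u\geq\log|a_T|$.

Take a point of height $H-4$ at which $|f|$ is maximal, and the point of height $H-6$ below it. We already know (a) on $K$. Applying it between these points we get $u(H-4)\leq u(y_0)+C$ for some $y_0\in[H-7,H-5]$. By convexity the slope of $u$ is at most $C$ for $y\leq H-7$. The same argument at the other end shows that $u$ is $C$-Lipschitz for $|y|\leq H-7$. By (H), applied along horizontal circles,
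\[
ce^{u(y)/k}\leq F\leq Ce^{u(y)/k}\qquad\text{for }|y|\leq H-8 .
\]
This proves (a) and (c).
\end{proof}

\subsection{Length estimates}

Let $\phi$ be as in Proposition \ref{prop:phi}. As $\area(\rho)>0$, properties (b) and (c) show that $\phi\neq0$. So $F$ is positive and continuous. We compare $\rho$ with $\phi$ by way of the conformal metrics $m\mu$ and $F\mu$.

\begin{lem}\label{lem:all}
For every non-contractible closed curve $\gamma$ we have
\[
\ell_\rho(\gamma)\leq C\ell_{m\mu}(\gamma)\qquad\text{and}\qquad\ell_{F\mu}(\gamma)\leq C\ell_\phi(\gamma).
\]
\end{lem}

\begin{proof}
Let $\alpha$ be a curve homotopic to $\gamma$, starting at $x_1$. Let $x_{i+1}$ be the first point after $x_i$ that has distance $r/5$ from $x_i$, and let $x_n$ be the last point found before $\alpha$ closes up. Since $\alpha$ does not lie in a chart, $n\geq2$. For $i<n$ let $\alpha_i$ be the arc from $x_i$ to $x_{i+1}$. We put $\alpha_n=\alpha_1$, and we note that $x_n$ is within $r/5$ of $x_1$.

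By the Cauchy--Schwarz inequality there is $t_i\in[\frac12,\frac34]$ such that the boundary of the disk $D_i=\iota_{x_i}(t_i\overline\D)$ has $\rho$-length at most $C\area_\rho(\iota_{x_i}(\D))^{1/2}$. This is at most $C$ times the $m\mu$-length of $\alpha_i$.

Lift the disks along $\alpha$ to the universal cover. We get a chain of closed Jordan disks, periodic under a deck transformation, in which consecutive disks meet. If a disk is contained in one of its neighbors, we delete it together with its translates. This does not change the property that consecutive disks meet. No disk is contained in its own translate, so the process ends with a non-empty chain. In this chain consecutive boundary circles meet. Following the circles from one intersection point to the next, we obtain a closed curve homotopic to $\gamma$ whose $\rho$-length is at most the total $\rho$-length of the $\partial D_i$. This proves the first inequality.

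For the second one write $\iota_{x_i}^*\phi=F(x_i)^kf\,dz^k$. By (a) we have $\sup_\D|f|\leq C$, and by the definition of $F$ we have $\sup_{\frac12\D}|f|\geq c$. Such functions form a compact family that does not contain $0$. Hence $|f|\geq c$ on $\frac12\D$ outside finitely many disks whose diameters have sum at most $1/20$. For $i<n$ the arc $\alpha_i$ lies in $\frac12\D$ and has Euclidean diameter at least $1/10$. Its $\phi$-length is therefore at least $cF(x_i)$. Also $F(x_n)\leq CF(x_1)$. Joining the $x_i$ cyclically by shortest paths gives a curve homotopic to $\gamma$. Its $F\mu$-length is at most $C\sum_iF(x_i)$, which is at most $C$ times the $\phi$-length of $\alpha$.
\end{proof}

\begin{lem}\label{lem:simple}
For every non-contractible simple closed curve $\gamma$ we have $\ell_{m\mu}(\gamma)\leq C\ell_{F\mu}(\gamma)$. If there are no tubes, this holds for all closed curves.
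\end{lem}

\begin{proof}
The last statement is property (b). For a tube $T$ let $\bar m(y)$ be the maximum of $m$ on the circle of height $y$. Then $\int_{-H'}^{H'}\bar m^2\,dy\leq4A_T$. So every vertical line in $T$ has $m\mu$-length at most $CHe_T$, and $m\leq Ce_T$ on some horizontal circle. Using this circle and two vertical segments we get:
\begin{itemize}
\item[$(*)$] An arc in $\overline T$ that joins the two boundary circles with horizontal displacement $n\in\R$ is homotopic, with fixed endpoints, to an arc of $m\mu$-length at most $C(H+|n|)e_T$.
\end{itemize}

For a smooth metric, a shortest curve in the class of $\gamma$ is simple \cite{fhs}. By approximation there is a simple curve $\alpha$ in this class, transverse to $\partial K$, whose $F\mu$-length is at most $2\ell_{F\mu}(\gamma)$.

An arc of $\alpha$ in a tube that returns to the same boundary circle is simple, so its horizontal displacement is less than $1$ in absolute value. By (a), replacing it by the homotopic boundary arc multiplies its $F\mu$-length by at most $C$. We push all such arcs just outside the tubes by an isotopy. Hence we may assume that $\alpha$ is simple, has no such arcs, and has $F\mu$-length at most $C\ell_{F\mu}(\gamma)$.

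If $\alpha$ lies in a tube or in an exceptional component, then it is homotopic to the core of this tube or of an adjacent tube $T$. In this case $\ell_{m\mu}(\gamma)\leq Ce_T$, while $\alpha$ has $F\mu$-length at least $ce_T$ by (c).

Otherwise $\alpha$ consists of parts in ordinary components, crossings of tubes, and arcs in exceptional components. We keep the parts of the first kind, which are controlled by (b). Let $\sigma$ be an arc in an exceptional component $P$, and let $L$ be its $\mu$-length. Up to sliding the endpoints along the boundary, a pair of pants contains only finitely many homotopy classes of simple arcs. Therefore $\sigma$ is homotopic with fixed endpoints to $\sigma_1\sigma_0\sigma_2$, where $\sigma_0$ has $\mu$-length at most $C$, and $\sigma_1,\sigma_2$ run in $\partial P$ and have $\mu$-length at most $C(1+L)$. We append $\sigma_1$ and $\sigma_2$ to the adjacent crossings. When this is done for all $\sigma$, we replace each crossing as in $(*)$.

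By (c), an original crossing of $T$ with displacement $n$ has $F\mu$-length at least $c(H+|n|)e_T$. An adjacent arc $\sigma$ has $F\mu$-length at least $cLe_T$, and it changes $n$ by at most $C(1+L)$. Finally $m\leq\sqrt{A_T}\leq He_T$ on $P$, so $\sigma_0$ has $m\mu$-length at most $CHe_T$. Each part of $\alpha$ is used a bounded number of times in these comparisons. Thus the $m\mu$-length of the new curve is at most $C$ times the $F\mu$-length of $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dom}]
For (i) we take $\eps=1/100$, and for (ii) we take $\eps$ depending only on $\lambda$. Lemmas \ref{lem:all} and \ref{lem:simple} give $\ell_\rho\leq C\ell_\phi$ on simple closed curves, so a constant multiple of $\phi$ is as required. The systole of a flat metric is attained on a simple curve, which gives the bounds on the systolic ratios. For the last statement we choose $\eps$ below the given bound on the hyperbolic systole, so that there are no tubes.
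\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
By Mirzakhani \cite[Section 4]{mi} (see also \cite{mo}), the hyperbolic metric has the following properties with probability tending to one:
\begin{itemize}
\item[--] $\lambda_1(X)\geq0.002$,
\item[--] the systole is at least $1/\log(g)$,
\item[--] the union $U$ of all non-contractible loops of length less than $\frac16\log(g)$ has area at most $g^{0.99}$.
\end{itemize}
Let $\rho$ be the hyperbolic metric, multiplied by $\log^2(g)$ on $U$. Then $\sy(\rho)\geq\frac16\log(g)$ and $\area(\rho)=(4\pi+o(1))g$. We apply Theorem \ref{thm:dom}(ii) to $\rho$.
\end{proof}

The spectral gap cannot simply be omitted from Theorem \ref{thm:dom}(ii). Fix the genus and pinch one separating geodesic. Then $a_T(\omega)=0$ for every abelian differential, so the core of the tube has $\omega$-length $O(e^{-2\pi H}\sqrt{\area(\omega)})$, whereas $\sr(\mu)$ is of order $1/H$. We do not know whether, for the homological systole, abelian differentials are optimal up to an absolute factor on every Riemann surface.

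\section{Short loops on surfaces of small gonality}

In this section we prove Theorems \ref{thm:gon} and \ref{thm:sharp}. The idea is that a meromorphic function of degree at most $d$ lets us cut $X$ along short curves into pieces whose genus is bounded in terms of $d$. We may replace $\rho$ by a slightly larger smooth positive metric, and we put $A=\area(\rho)$.

\subsection{Cutting the surface}

\begin{lem}\label{lem:cut}
Let $X$ have gonality at most $d$ and let $N\geq4d$. Then there are connected subsurfaces $P_i\subset X$ with disjoint interiors and genera $1\leq h_i\leq N$ such that
\[
\sum_ih_i\geq\Big(1-\frac{48d}N\Big)g,\qquad\sum_i\operatorname{length}(\partial P_i)\leq60\sqrt{\frac{dAg}N}.
\]
Either the only subsurface is $X$ itself, or there are at most $16dg/N$ of them.
\end{lem}

\begin{proof}
Let $f$ be a non-constant meromorphic function of least degree $d'\leq\min\{d,g+1\}$. Let $b$ be the measure on the sphere that counts the critical values of $f$ with multiplicity. Its atoms are smaller than $d$. By the Riemann--Hurwitz formula its total mass lies between $2g$ and $4g$. If this mass is at most $N$, we take $X$ as the only subsurface. So assume that it exceeds $N$.

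Let $\tau$ be the conformal metric on the sphere that is the sum of the push-forwards of $\rho$ from the $d'$ sheets. The $\tau$-length of a curve is the $\rho$-length of its full preimage, and $\area(\tau)\leq dA$ by the Cauchy--Schwarz inequality.

\medskip
\emph{Step 1.} Let $D$ be a domain in the sphere bounded by finitely many disjoint piecewise analytic Jordan curves, with $b(D)>N$. We cut $D$ into two such domains, each of mass at least $b(D)/4$, along curves of $\tau$-length at most $2\sqrt{\area_\tau(D)}$. This is a version of the separator construction of Miller, Teng, Thurston and Vavasis \cite{mttv}.

By Koebe's theorem we may identify $D$ conformally with the complement of finitely many disjoint round disks in $S^2\subset\R^3$. By the centerpoint theorem there is a point such that every closed half-space containing it has mass at least $b(D)/4$. As the atoms are smaller than $b(D)/4$, this point lies in the open unit ball. The M\"obius group acts projectively and transitively on the ball, so we may assume that the point is the origin. Extend $\tau$ from $D$ by zero. The mean $\tau$-length of a great circle is
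\[
\frac12\int_{S^2}\tau\leq\sqrt{\pi\area_\tau(D)} .
\]
We choose a great circle of $\tau$-length at most $2\sqrt{\area_\tau(D)}$ that avoids the atoms and the images of the corners and is transverse to $\partial D$. It meets each removed disk in at most one arc. Hence it cuts $D$ into exactly two domains, and they are as required.

\medskip
\emph{Step 2.} We start with the sphere and repeat Step 1 until all domains have mass at most $N$. The final domains have mass at least $N/4$, so their number $n$ is at most $16g/N$.

Consider the domains occurring in this process whose mass lies in $((4/3)^jN,(4/3)^{j+1}N]$, where $j\geq0$. They are disjoint, because each cut reduces the mass by a factor of at most $3/4$. So there are at most $(3/4)^j4g/N$ of them. By the Cauchy--Schwarz inequality the total $\tau$-length of all cuts is at most
\[
\sum_{j\geq0}2\sqrt{dA\,(3/4)^j\,4g/N}\leq30\sqrt{dAg/N}.
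\]

\medskip
\emph{Step 3.} For a final domain $D$ let $h_D$ be the sum of the genera of the components of $f^{-1}(D)$. Every boundary curve of $D$ has at most $d'$ preimages. The Riemann--Hurwitz formula therefore gives
\[
h_D=\tfrac12b(D)-d+\delta_D\quad\text{with }\delta_D\geq0 .
\]
Hence $\sum_Dh_D\geq g-dn$. Since $\sum_Dh_D\leq g$, we also have $\sum_D\delta_D\leq dn$. If $h_D>N$, then $h_D\leq2\delta_D$. Thus the domains with $h_D\leq N$ account for genus at least $g-3dn$. Let the $P_i$ be the components of positive genus of their preimages. There are at most $dn$ of them, and each cut is counted at most twice in their boundaries.
\end{proof}

Given $s>0$, we close each $P_i$ up to a surface $\hat P_i$ of genus $h_i$. We attach a flat cylinder of height $s/2$ to each boundary curve, and close the free end of the cylinder by a disk of negligible area. After a smoothing, and up to errors that we may take arbitrarily small,
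\begin{equation}\label{eq:capped}
\sum_i\area(\hat P_i)\leq A+30s\sqrt{dAg/N}.
\end{equation}
A non-contractible loop in $\hat P_i$ meets $P_i$. If it is shorter than $s$, it does not reach the disks, and so it can be pushed into $P_i$ without increasing its length.

The resulting loop is not contractible in $X$. Indeed, collapsing the complement of $P_i$ maps $X$ to the surface $\hat P_i$ with finitely many points identified, and $\pi_1(\hat P_i)$ injects into the fundamental group of this space. Furthermore, suppose that for each $i$ we have a family of loops in $P_i$ that is homologically independent in $\hat P_i$. Then the union of these families is independent in $X$, as one sees from the intersection numbers with cycles in the $P_i$.

\subsection{Length estimates}

\begin{proof}[Proof of Theorem \ref{thm:gon}]
(i) We use the following theorem of Balacheff, Parlier and Sabourau \cite{bps}. For $0<\delta<1$ there is a constant $B$ such that every closed orientable Riemannian surface of genus $h\geq1$ and area $a$ has $\lfloor(1-\delta)h\rfloor$ homologically independent loops of length at most $B\log(h+1)\sqrt{a/h}$.

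Put $\delta=(1-\theta)/4$. We apply Lemma \ref{lem:cut} with $N=Md^2$, and we set
\[
s=2B\log(N+1)\sqrt{\frac{3A}{\delta g}} .
\]
Here $M$ depends only on $\theta$. We take it so large that, for all $d\geq2$, we have $48d/N\leq\delta$ and the last term of \eqref{eq:capped} is at most $A$. If the only subsurface is $X$, then $g\leq N$ and the quoted theorem gives the claim.

Otherwise we discard the indices with $\area(\hat P_i)>3Ah_i/(\delta g)$. By \eqref{eq:capped} they have total genus at most $\delta g$. Each remaining $\hat P_i$ has $\lfloor(1-\delta)h_i\rfloor$ independent loops of length at most $s/2$, which we push into $P_i$. The number of independent loops obtained on $X$ is at least
\[
(1-\delta)(1-2\delta)g-16dg/N\geq(1-4\delta)g=\theta g .
\]
Their lengths are as claimed.

(ii) We take $N=d\log^4(d)$ and $s=\sy(\rho)$. Then every $\hat P_i$ has systole at least $s$. The systolic ratio in genus $h\geq1$ is bounded \cite{gr}, and it is at most $(\frac1\pi+o(1))\log^2(h)/h$ as $h\to\infty$ \cite{ks1}. Since $h_i\leq N$, it follows that, uniformly in $i$ as $d\to\infty$,
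\[
s^2h_i\leq\Big(\frac1\pi+o(1)\Big)\log^2(d)\area(\hat P_i).
\]
We sum over $i$ and use Lemma \ref{lem:cut} and \eqref{eq:capped}. For $\xi=s\sqrt{g/A}/\log(d)$ we get
\[
\xi^2\leq\Big(\frac1\pi+o(1)\Big)\Big(1+\frac{30\,\xi}{\log(d)}\Big).
\]
Hence $\xi^2\leq\frac1\pi+o(1)$.
\end{proof}

\subsection{Construction of examples}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The upper bound is Theorem \ref{thm:gon}(i) with $\theta=1/2$. For the lower bound, $c$ denotes positive absolute constants.

First let $d$ be bounded. Take a horizontal cylinder made of $2g-1$ unit squares, and glue its upper edges to its lower edges in reversed order. This is a hyperelliptic translation surface of genus $g$ with systole at least $1$, which settles this case.

Now let $d$ be large. We use congruence covers and slits, as in \cite{do} and \cite{bmm}, and arrange that the result has a map of small degree to a torus.

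\medskip
\emph{Step 1.} Fix a translation surface $S_0$ of genus two made of three unit squares. Its fundamental group is a subgroup of the right-angled pentagon reflection group, so it embeds in $\mathrm{GL}_5(\Z)$. Let $S_1$ be the cover defined by the kernel of reduction modulo $p=\lfloor d^{1/100}\rfloor$. Its degree $n$ is at most $p^{25}\leq d^{1/4}$. A non-trivial element of the kernel has an entry of absolute value at least $p-1$, and hence word length at least $c\log(p)$. This is the argument of Margulis \cite{ma}. Thus $\sy(S_1)\geq10L$ with $L=c\log(d)$.

\medskip
\emph{Step 2.} Let $\Lambda\subset\Z^2$ be the lattice of absolute periods of $S_1$. The map $S_1\to\C/\Lambda$ has degree at most $3n$ and is surjective on fundamental groups. Put
\[
t=\big\lfloor\sqrt{(g-1)/n}\big\rfloor\geq cd^{3/8},\qquad E=\C/t\Lambda .
\]
The preimage of $t\Lambda$ in $\pi_1(S_1)$ defines a cover $S_2$ of $S_1$ of degree $t^2$. It has genus $t^2n+1$, area $3t^2n$ and systole at least $10L$. It has a translation map of degree at most $3n$ to $E$. The missing genus is $\nu=g-1-t^2n\leq3tn$.

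\medskip
\emph{Step 3.} The torus $E$ has systole at least $t\geq10L$ and contains an embedded square of side $t/2$. Since $t/(nL^2)\to\infty$ as $d\to\infty$, we can place $\nu$ segments of length $L$ in $E$ that avoid the branch values and have mutual distances at least $5L$. We slit $E$ along each segment and $S_2$ along one of its lifts, and glue the two slits crosswise. Let $S$ be the resulting surface; if $\nu=0$ we put $S=S_2$.

Each gluing creates two cone points of angle $4\pi$, so $S$ has genus $g$. Its area is at most $6g$. It maps holomorphically to $E$ with degree at most $3n+1$, so its gonality is at most $6n+2\leq d$.

A closed geodesic of $S$ that misses the slits is a closed geodesic of $S_2$ or of $E$, and has length at least $10L$. Suppose that a closed geodesic shorter than $2L$ meets a slit. The $L$-neighborhoods of this slit in $S_2$ and in $E$ are embedded disks that meet no other slit. After the gluing they form an annulus containing the geodesic. The core of this annulus is the closed geodesic of length $2L$ formed by the two glued segments. In non-positive curvature, closed geodesics are non-contractible and minimize length in their homotopy classes, so this is a contradiction. Therefore $\sy(S)\geq2L$ and
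\[
\sr(S)\geq\frac{4L^2}{6g}\geq c\,\frac{\log^2(d)}{g}. \qedhere
\]
\end{proof}

\end{document}
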